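\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\newtheorem*{definition*}{Definition}
\newtheorem*{hyp}{Hypotheses H}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Z}{Z}
\DeclareMathOperator{\C}{C}

\newcommand{\FF}{\mathbf{F}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}

\title[Jordan's theorem for K\"ahler manifolds]{Jordan's theorem for
diffeomorphism groups of K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

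\begin{document}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold. We prove that the finite groups of
diffeomorphisms of $X$ have abelian subgroups of bounded index, unless the
rational cohomology ring of $X$ has that of the $2$-torus as a tensor factor.
We also prove that the finite groups of diffeomorphisms of any closed
symplectic manifold have subgroups of bounded index and nilpotency class at
most two, and abelian ones if $b_1\le 1$. The groups are not assumed to
preserve any geometric structure. Our proofs rely on a theorem of Csik\'os,
Pyber and Szab\'o which depends on the Classification of Finite Simple Groups.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of C.~Jordan, every finite subgroup of $\GL(d,\CC)$ is abelian up
to an index that depends only on $d$. \'E.~Ghys conjectured that the same holds
in the diffeomorphism group of a closed manifold. Mundet i Riera and Turull
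\cite{MT} gave a group theoretic criterion for proving statements of this kind,
and we use their terminology.

\begin{definition*}
A collection of finite groups satisfies $\mathcal J(C,d)$ if each of its
members has an abelian subgroup with at most $d$ generators and index at most
$C$. A group is \emph{Jordan} if its finite subgroups satisfy $\mathcal J(C,d)$
for some $C$ and $d$.
\end{definition*}

Ghys's conjecture holds for tori \cite{M0}, and for homology spheres and
manifolds with nonzero Euler characteristic \cite{M1}. Csik\'os, Pyber and
Szab\'o \cite{CPS1}, adapting a construction of Zarhin \cite{Za}, showed that it
fails for $T^2\times S^2$. They later proved that it holds for all closed
manifolds if ``abelian'' is replaced by ``nilpotent'' \cite{CPS2}. These results
lead to two questions, both discussed in the survey \cite{M4}. For which
manifolds is the original conjecture true? When it fails, is nilpotency class
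two enough?

For birational groups of complex projective varieties there are good answers.
The group is Jordan if the variety has irregularity zero \cite{PS,Bi}, and
class two always suffices \cite{Gu}. Our purpose is to obtain answers of the
same strength for the diffeomorphism groups of these varieties. All manifolds
below are connected. Our main result is the following (Theorem
\ref{te:lefschetz} and Corollary \ref{co:kahler}).

\begin{teoA}
Let $X$ be a compact K\"ahler manifold of complex dimension $n$.
\begin{enumerate}
\item If there is no isomorphism of graded algebras
$$H^*(X;\QQ)\simeq H^*(T^2;\QQ)\otimes B,$$
then the finite subgroups of $\Diff(X)$ satisfy $\mathcal J(C,n)$ for some $C$.
\item If $\Diff(X)$ is not Jordan, then for arbitrarily large $m$ there are a
finite subgroup $G$ of $\Diff(X)$, a surjection from $G$ to the group $T^2[m]$
of $m$-torsion translations of $T^2$, and a smooth equivariant map $X\to T^2$.
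\item If the conclusion of {\rm(2)} holds, then $\Diff(X\times S^2)$ is not
Jordan.
\end{enumerate}
\end{teoA}

Thus every K\"ahler counterexample to Ghys's conjecture maps to $T^2$ in the
way that $T^2\times S^2$ does, and such maps are enough to produce a
counterexample after multiplying by $S^2$. Part (1) applies to every simply
connected compact K\"ahler manifold. A simple case with zero Euler
characteristic is the blow-up of $\CC\PP^3$ along a smooth plane quartic.

The answer to the second question needs much less than a K\"ahler structure
(Theorem \ref{te:classtwo} and Corollary \ref{co:degreetwo}).

\begin{teoB}
Let $X$ be a closed oriented smooth $2n$-manifold, and suppose that
$\omega^n\ne0$ for some $\omega\in H^2(X;\QQ)$. There is a constant $C$ such
that every finite subgroup of $\Diff(X)$ has a subgroup of index at most $C$
which is nilpotent of class at most two. If $b_1(X)\le1$, then $\Diff(X)$ is
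Jordan.

The statement on class two holds, more generally, for every closed smooth
manifold with an oriented finite cover whose top rational cohomology is spanned
by a product of Pontryagin classes and classes of degree at most two.
\end{teoB}

Part of this survives for continuous actions (Theorem \ref{te:topological}).

\begin{teoC}
Let $X$ be a K\"ahler manifold as in Theorem A{\rm(1)}, or a closed oriented
topological $2n$-manifold with $b_1(X)=0$ and $\omega^n\neq0$ for some
$\omega\in H^2(X;\QQ)$. Then the groups of homeomorphisms of $X$ of odd order
satisfy $\mathcal J(C,n)$ for some $C$.
\end{teoC}

The example $T^2\times S^2$ shows that neither class two nor the bound
$b_1\le 1$ can be improved in Theorem B. The example $\CC\PP^n$ shows that the
number of generators in Theorem A(1) is optimal. There are many K\"ahler
counterexamples, since $\Diff(T^2\times Y)$ is not Jordan whenever
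$\mathrm{SU}(2)$ or $\mathrm{SO}(3)$ acts effectively on $Y$ \cite{M6}.

We do not obtain a complete classification. The splitting in Theorem A(1) is
necessary for the failure of the conjecture, but tori show that it is not
sufficient. We make no claim about manifolds outside the classes above, and we
do not know whether Theorem C holds for groups of even order.

The closest earlier work is \cite{M2}, where the statement on class two, and
the Jordan property for $b_1=0$, are proved for finite groups of
\emph{symplectomorphisms}. The idea of lifting actions to a line bundle comes
from there. That paper uses an invariant almost complex structure, which
arbitrary finite groups of diffeomorphisms need not have. Class two is known for
closed smooth $4$-manifolds \cite{MSa}. Finite \emph{abelian} actions on
K\"ahler manifolds are studied in \cite{M5}, from which we take the description
of the rotation homomorphism by a spectral sequence differential. Splittings of
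the cohomology in the presence of torus actions appear in \cite{LO}.

The proof has three steps. We attach to each element of a finite group a
derivation of degree $-1$ of the cohomology, and call its value on $\omega$ the
flux. An index argument shows that an element of zero flux has a bounded power
with a fixed point. Finally, a theorem of \cite{M3} and the tangent
representation show that the kernel of the flux is central up to bounded index.
The Classification of Finite Simple Groups enters through \cite{CPS2} and
\cite{M3}.

\section{Preliminary lemmas}\label{sec:preliminary}

We first state the results on group actions that we quote. The \emph{rank} of a
finite group is the least $r$ such that all of its subgroups can be generated
by $r$ elements.

\begin{lem}\label{le:quoted}
Let $X$ be a closed topological manifold. There is a constant $c$ such that the
following hold for every finite group $G$ acting continuously and effectively
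on $X$.
\begin{enumerate}
\item $G$ has a nilpotent subgroup of index at most $c$ which acts trivially on
$H^*(X;\ZZ)$.
\item If $G$ is a $p$-group, then its rank is at most $c$, and $X^G$ has at
most $c$ connected components.
\item If every element of $G$ has a fixed point, then some subgroup of index at
most $c$ has a fixed point.
\item If $G$ is a $p$-group with a fixed point, then $G$ is isomorphic to a
subgroup of $\GL(\dim X,\RR)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is the main theorem of \cite{CPS2}, combined with Minkowski's bound on
the finite groups of automorphisms of a finitely generated abelian group. Mann
and Su \cite{MS} bound the rank of the elementary abelian subgroups of $G$, and
this bounds the rank of a finite $p$-group, independently of $p$; see
\cite[Lemma 5]{Ro}. The number of components of $X^G$ is at most
$\dim H_*(X;\FF_p)$ by Smith theory \cite[Chap.~III]{Br}, and this is bounded
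independently of $p$. Part (3) is proved in \cite{M3}. For (4) see
\cite[Lemma 11.4]{M4}.
\end{proof}

\begin{lem}\label{le:pgroups}
Let $P$ be a finite $p$-group of rank at most $r$.
\begin{enumerate}
\item For each integer $\delta\ge1$, there is a subgroup of $P$, of index
bounded in terms of $r$ and $\delta$, all of whose elements are $\delta$-th
powers in $P$.
\item The intersection of all subgroups of $P$ of index at most $c$ is a
characteristic subgroup, of index bounded in terms of $r$ and $c$.
\item If $N\trianglelefteq P$ and $P/N$ is abelian with at most $s$ generators,
then $P$ has an abelian subgroup with at most $s$ generators and index at most
$|N|^{r+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $p\nmid\delta$, take $P$ itself. Otherwise $p\le\delta$; let $p^j$ be the
$p$-part of $\delta$. By \cite[Theorem 2.13]{DDMS}, $P$ has a powerful subgroup
$U$ of index bounded in terms of $p$ and $r$. By \cite[Theorem 2.7]{DDMS}, the
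$p^j$-th powers of the elements of $U$ form a subgroup of index at most $p^{jr}$
in $U$. They are also $\delta$-th powers.

(2) The intersection contains the common kernel of all homomorphisms from $P$
to the symmetric group $S_c$, and there are at most $(c!)^r$ of these.

(3) Each conjugacy class of $P$ lies in a coset of $N$. Hence the centralizer
of an element has index at most $|N|$, and $[P:\Z(P)]\le|N|^r$. The group
$\Z(P)/(\Z(P)\cap N)$ embeds in $P/N$, so it has at most $s$ generators. Lifts
of these generate a subgroup of $\Z(P)$ of index at most $|N|$.
\end{proof}

Let $X$ be a closed oriented topological manifold. Write $H^q=H^q(X;\ZZ)$, and
let $\Lambda^q$ be its quotient by the torsion subgroup. Note that
$H^1=\Lambda^1$. Suppose that a finite group $G$ acts on $X$, trivially on
$H^*$. The Serre spectral sequence of the Borel fibration $X\to X_G\to BG$ gives
maps
$$
H^q\xrightarrow{\ d_2\ }H^2(G;H^{q-1})\longrightarrow H^2(G;\Lambda^{q-1})
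=\Hom(G,\Lambda^{q-1}\otimes\QQ/\ZZ).
$$
Evaluating at $g\in G$ we obtain $D_g:H^q\to\Lambda^{q-1}\otimes\QQ/\ZZ$. This
map is additive in $g$, and it is unchanged when $G$ is replaced by a subgroup
containing $g$. Since the spectral sequence is multiplicative,
\begin{equation}\label{eq:leibniz}
D_g(xy)=D_g(x)\,y+(-1)^{|x|}x\,D_g(y).
\end{equation}
Fix $\omega\in H^2$. We define the \emph{flux} and \emph{rotation}
homomorphisms by
\begin{align*}
\phi&:G\to H^1\otimes\QQ/\ZZ,&\phi(g)&=D_g(\omega),\\
\rho&:G\to\Hom(H^1,\QQ/\ZZ),&\rho(g)&=D_g|_{H^1}.
\end{align*}
Let $\Der(X)$ be the space of derivations of degree $-1$ of $H^*(X;\QQ)$, and
set
$$
f(X,\omega)=\dim\{D\omega: D\in\Der(X)\}\le b_1(X).
$$

\begin{lem}\label{le:fluxrank}
There is a constant $c$, depending only on $X$, such that every $G$ as above
has a subgroup $G_1$ of index at most $c$ for which $\phi(G_1)$ can be generated
by $f(X,\omega)$ elements.
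\end{lem}

\begin{proof}
Let $E$ and $E'$ be the lattices of homomorphisms of degree $-1$ from
$\Lambda^*$ and from $\Lambda^*\otimes\Lambda^*$, respectively, to $\Lambda^*$.
Define $\Delta:E\to E'$ by
$$
(\Delta D)(x\otimes y)=D(xy)-D(x)y-(-1)^{|x|}xD(y).
$$
Its kernel $\mathcal D$ is a lattice in $\Der(X)$. By the Smith normal form of
$\Delta$, there is an integer $e_1\geq1$ which multiplies the kernel of
$\Delta\otimes\QQ/\ZZ$ into $\mathcal D\otimes\QQ/\ZZ$. Let $e_2\geq1$ annihilate
the torsion of $H^*$. Then $e_2D_g$ factors through $\Lambda^*$, and by
\eqref{eq:leibniz} it lies in the kernel of $\Delta\otimes\QQ/\ZZ$.

So, with $e=e_1e_2$, the group $e\,\phi(G)$ lies in the image $W$ of
$\mathcal D\otimes\QQ/\ZZ$ under evaluation at $\omega$. We have
$W\simeq(\QQ/\ZZ)^{f(X,\omega)}$. The group $\phi(G)/(\phi(G)\cap W)$ has at most
$b_1(X)$ generators and is annihilated by $e$. Hence $G_1=\phi^{-1}(W)$ has index
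at most $e^{b_1(X)}$.
\end{proof}

Suppose that $\dim X=2n$. We say that $\omega$ is a \emph{Lefschetz class} if
$v=\int_X\omega^n$ is not zero and the form
$$
Q(a,b)=n\int_Xa\,b\,\omega^{n-1}
$$
is nondegenerate on $H^1(X;\QQ)$.

\begin{lem}\label{le:lefschetz}
Let $\omega$ be a Lefschetz class.
\begin{enumerate}
\item For $g\in G$ and $a\in H^1$ we have $Q(a,\phi(g))=v\,\rho(g)(a)$ in
$\QQ/\ZZ$.
\item $f(X,\omega)$ is the dimension of the image of the restriction map
$\Der(X)\to\Hom(H^1,\QQ)$.
\item If $f(X,\omega)\ge2$, then $H^*(X;\QQ)\simeq H^*(T^2;\QQ)\otimes B$ for some
graded algebra $B$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $a\,\omega^n=0$ for reasons of degree. Applying $D=D_g$ or
$D\in\Der(X)$ gives
$$
0=D(a)\,\omega^n-n\,a\,D(\omega)\,\omega^{n-1}.
$$
This proves (1). It also shows that $D\omega$ and $D|_{H^1}$ determine each
other for $D\in\Der(X)$, which proves (2).

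(3) Set $R=H^*(X;\QQ)$. By (2) there are $D_1,D_2\in\Der(X)$ and
$a_1,a_2\in R^1$ with $D_ia_j=\delta_{ij}$. Let $\bigwedge(e_i)$ be an exterior
algebra on a generator of degree one. Since $e_i^2=0$, the map
$$
\theta_i:R\to\textstyle\bigwedge(e_i)\otimes R,\qquad\theta_i(x)=x+e_iD_i(x),
$$
is a homomorphism of graded algebras. Let $B=R/(a_1,a_2)$. Composing
$(1\otimes\theta_2)\theta_1$ with the projection $R\to B$ we obtain a
homomorphism $\Psi:R\to\bigwedge(e_1,e_2)\otimes B$. It sends $a_j$ to $e_j$, and
modulo the nilpotent ideal $(e_1,e_2)$ it is the projection to $B$. Hence $\Psi$
is onto. On the other hand $R$ is spanned by the products of $1$, $a_1$, $a_2$
and $a_1a_2$ with lifts of a basis of $B$. So $\dim R\le4\dim B$, and $\Psi$ is
an isomorphism.
\end{proof}

The next lemma will turn index computations into fixed points. We write
$R(\Gamma)$ for the complex representation ring of $\Gamma$, and $\ZZ_p$ for the
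$p$-adic integers.

\begin{lem}\label{le:divisibility}
Let $\Gamma$ be a cyclic $p$-group and let $\Gamma_0$ be a subgroup. If the
character of $\tau\in R(\Gamma)\otimes\ZZ_p$ vanishes outside $\Gamma_0$, then
$[\Gamma:\Gamma_0]$ divides $\dim\tau$ in $\ZZ_p$.
\end{lem}

\begin{proof}
Let $\chi$ be a linear character with kernel $\Gamma_0$. Then $\chi\tau$ and
$\tau$ have the same character, so they are equal. Thus the multiplicities in
$\tau$ are constant on the cosets of $\langle\chi\rangle$, a group of order
$[\Gamma:\Gamma_0]$.
\end{proof}

Our last lemma pulls back the construction of \cite{Za,CPS1}.

\begin{lem}\label{le:pullback}
Let $X$ be a closed smooth manifold and let $G$ be a finite subgroup of
$\Diff(X)$. Suppose that there are a surjection $G\to T^2[m]$ and a smooth
equivariant map $\alpha:X\to T^2$. Then $\Diff(X\times S^2)$ has a finite
subgroup all of whose abelian subgroups have index at least $m/2$.
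\end{lem}

\begin{proof}
View $T^2$ as an elliptic curve, and let $L$ be a holomorphic line bundle of
degree $2m$ on it. The translations in $T^2[2m]$ lift to automorphisms of $L$,
uniquely up to scalars, and commutators of lifts give a nondegenerate
alternating pairing on $T^2[2m]$ \cite[\S23]{Mu}. The restriction of the pairing
to $T^2[m]$ has radical of order at most $4$, so its isotropic subgroups have
order at most $2m$. Choose lifts of order $m$ of two generators of $T^2[m]$.
They generate a finite group $\Theta$ which maps onto $T^2[m]$. An abelian
subgroup of $\Theta$ has isotropic image, and hence index at least $m/2$.

The group $\Theta$ acts effectively on the $S^2$-bundle $S=\PP(L\oplus\CC)$ over
$T^2$. This bundle is smoothly trivial, because $L$ has even degree. The fibre
product of $G$ and $\Theta$ over $T^2[m]$ acts effectively on
$\alpha^*S\simeq X\times S^2$, and it maps onto $\Theta$. The lemma follows.
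\end{proof}

\section{Results}\label{sec:results}

Up to Theorem \ref{te:classtwo} we work under the following assumptions, and the
constants depend only on $X$ and $\omega$.

\begin{hyp}
$X$ is a closed oriented smooth manifold of dimension $2n$, and
$\omega\in H^2(X;\ZZ)$. There are an integer $k\ge0$ and a polynomial $\Pi$ in
the rational Pontryagin classes of $X$ such that $\int_X\omega^k\,\Pi\ne0$.
\end{hyp}

These hold in particular if $\omega^n\neq0$.

\begin{lem}\label{le:fixedpoint}
Assume Hypotheses H. There is an integer $\delta\ge1$ with the following
property. If $g\in\Diff(X)$ has prime power order, acts trivially on
$H^*(X;\ZZ)$, and satisfies $\phi(g)=0$, then $g^\delta$ has a fixed point.
\end{lem}

\begin{proof}
We first define $\delta$. Let $\mathcal P\subseteq H^*(X;\QQ)$ be the subalgebra
generated by the Pontryagin classes. Call a bundle \emph{natural} if it is a
tensor product of exterior powers of $TX\otimes\CC$. The Chern characters of the
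natural bundles span a subalgebra of $\mathcal P$. It contains the Chern
characters of all Adams operations on $TX\otimes\CC$, hence all homogeneous
components of $\ch(TX\otimes\CC)$. So it equals $\mathcal P$.

Let $L$ be a line bundle with $c_1(L)=\omega$, and let $V$ be natural. By the
index theorem \cite{ASi}, the signature operator twisted by $V\otimes L^j$ has
index
$$
I_V(j)=\int_Xe^{j\omega}\,\ch(V)\,\mathcal L,
$$
where $\mathcal L\in\mathcal P$ has constant term $2^n$. Since $\mathcal L$ is
invertible in $\mathcal P$, there is a natural $V$ with
$\int_X\omega^k\ch(V)\mathcal L\ne0$. Then $I_V$ is a nonzero polynomial. Fix an
integer $j$ with $I_V(j)\ne0$, and set $\delta=|I_V(j)|$.

Now let $\Gamma=\langle g\rangle$. Since $H^1$ is torsion free, $\phi(g)=0$ means
that $d_2\omega=0$ in the spectral sequence of $X_\Gamma\to B\Gamma$. Also
$d_3\omega=0$, because $H^3(\Gamma;\ZZ)=0$. So $\omega$ extends to
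$H^2(X_\Gamma;\ZZ)$, and by \cite{HY} the action of $\Gamma$ lifts to $L$. The
group $\Gamma$ also acts on $V$, and it preserves the orientation. With invariant
metrics and connections, the twisted signature operator is $\Gamma$-invariant,
and it has an index $\tau\in R(\Gamma)$ of dimension $\pm\delta$. By the
Lefschetz theorem of Atiyah and Segal \cite{ASe}, the character of $\tau$
vanishes at the elements without fixed points.

The subgroups of $\Gamma$ are totally ordered, so there is a largest subgroup
$\Gamma_0$ with a fixed point, and no element outside $\Gamma_0$ has one. By
Lemma \ref{le:divisibility}, $[\Gamma:\Gamma_0]$ divides $\delta$. Hence
$g^\delta\in\Gamma_0$.
\end{proof}

\begin{lem}\label{le:normal}
Assume Hypotheses H. There is a constant $C_1$ with the following property. Let
$P\subseteq\Diff(X)$ be a finite $p$-group acting trivially on $H^*(X;\ZZ)$, and
let $K$ be the kernel of $\phi$ on $P$. Then $K$ has a characteristic abelian
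subgroup $A$, with at most $n$ generators, such that $X^A\ne\emptyset$ and
$[K:A]\le C_1$.
\end{lem}

\begin{proof}
By Lemma \ref{le:quoted}(2), the rank of $K$ is bounded. By Lemmas
\ref{le:pgroups}(1) and \ref{le:fixedpoint}, $K$ has a subgroup of bounded index
all of whose elements have fixed points. By Lemma \ref{le:quoted}(3), a further
subgroup of bounded index fixes a point $x$. Since $X$ is connected, this
subgroup acts faithfully on $T_xX$. By Jordan's theorem and Lemma
\ref{le:pgroups}(2), it contains an abelian subgroup $A_0$ which is
characteristic and of bounded index in $K$.

Let $A$ be the group of squares of elements of $A_0$. It is characteristic in
$K$, and $[A_0:A]\le2^{2n}$. The representation of $A_0$ on $T_xX$ is a sum of
real lines and at most $n$ complex lines, and $A$ acts trivially on the real
lines. So $A$ embeds in $(S^1)^n$ and has at most $n$ generators.
\end{proof}

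\begin{lem}\label{le:central}
Assume Hypotheses H. There is a constant $C_2$ such that, for $P$ and $A$ as in
Lemma \ref{le:normal}, we have $[P:\C_P(A)]\le C_2$.
\end{lem}

\begin{proof}
The subgroup $A$ is normal in $P$, so $P$ permutes the components of $X^A$. By
Lemma \ref{le:quoted}(2), the stabilizer $P_1$ of a component $F$ has bounded
index in $P$. Let $\Sigma$ be the set of linear characters of $A$ which occur in
$T_yX\otimes\CC$ for $y\in F$. It has at most $2n$ elements, and it does not
depend on $y$, since $F$ is connected.

For $h\in P_1$, the differential $T_yX\to T_{hy}X$ intertwines the action of
$a\in A$ with that of $hah^{-1}$. Hence $P_1$ permutes $\Sigma$ by conjugation.
The characters in $\Sigma$ separate the elements of $A$, because $A$ acts
faithfully on $T_yX$. So the kernel of this permutation action centralizes $A$,
and it has index at most $(2n)!$ in $P_1$.
\end{proof}

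\begin{lem}\label{le:structure}
Assume Hypotheses H. There is a constant $C_3$ with the following property. Let
$G\subseteq\Diff(X)$ be a finite group acting trivially on $H^*(X;\ZZ)$, and
suppose that $\phi(G)$ has at most $s$ generators. Then there are subgroups
$A\subseteq G_0\subseteq G$ such that $[G:G_0]\le C_3$, the group $A$ is central
in $G_0$ and has at most $n$ generators, and $G_0/A$ is abelian with at most $s$
generators.
\end{lem}

\begin{proof}
By Lemma \ref{le:quoted}(1) we may assume that $G$ is nilpotent. Let $P$ be its
Sylow $p$-subgroup, and let $A_p\subseteq K\subseteq P$ be given by Lemma
\ref{le:normal}. Set $P_1=\C_P(A_p)$, which contains $A_p$. The group $P_1/A_p$
has the normal subgroup $(K\cap P_1)/A_p$, of order at most $C_1$. The quotient
is $\phi(P_1)$, which is abelian with at most $s$ generators.

By Lemmas \ref{le:pgroups}(3) and \ref{le:central}, there is a subgroup $G_p$,
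with $A_p\subseteq G_p\subseteq P_1$, such that $G_p/A_p$ is abelian with at most
$s$ generators and $[P:G_p]\le c$. Here $c$ does not depend on $G$, $p$ or $s$.
Since $[P:G_p]$ is a power of $p$, we have $G_p=P$ for $p>c$. Hence
$G_0=\prod_pG_p$ has index at most $c^c$ in $G$, and we may take
$A=\prod_pA_p$.
\end{proof}

\begin{teo}\label{te:classtwo}
Assume Hypotheses H, and set $f=f(X,\omega)$. There is a constant $C_0$ such
that every finite subgroup of $\Diff(X)$ has a subgroup of index at most $C_0$
which is a central extension of an abelian group with at most $f$ generators by
an abelian group with at most $n$ generators. In particular, this subgroup is
nilpotent of class at most two. If $f\le1$, then the finite subgroups of
$\Diff(X)$ satisfy $\mathcal J(C_0,n+f)$.
\end{teo}

\begin{proof}
Apply Lemmas \ref{le:quoted}(1), \ref{le:fluxrank} and \ref{le:structure} in
turn. For the last statement, note that a central extension of a cyclic group is
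abelian.
\end{proof}

Since $f(X,\omega)\le b_1(X)$, this proves the first paragraph of Theorem B. The
second paragraph is the following corollary.

\begin{cor}\label{co:degreetwo}
Let $Y$ be a closed smooth manifold with an oriented finite cover $X$. Suppose
that
$$
\int_Xa_1\cdots a_l\,\omega_1\cdots\omega_k\,\Pi\ne0,
$$
where $a_i\in H^1(X;\ZZ)$, $\omega_j\in H^2(X;\ZZ)$, and $\Pi$ is a monomial in
the Pontryagin classes. Then the finite subgroups of $\Diff(Y)$ have subgroups
of bounded index which are nilpotent of class at most two.
\end{cor}

\begin{proof}
Let $u_1,\dots,u_l$ be a basis of $H^1(T^l;\ZZ)$. On the even dimensional
manifold $X\times T^l$, consider
$\omega=\sum s_ia_iu_i+\sum t_j\omega_j$. The integral of $\omega^{l+k}\Pi$ is a
polynomial in the $s_i$ and $t_j$ in which $s_1\cdots s_l\,t_1\cdots t_k$ has
nonzero coefficient. So Hypotheses H hold for $X\times T^l$ and some integer
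values of the $s_i$ and $t_j$. As $\Diff(X)$ embeds in $\Diff(X\times T^l)$, the
conclusion holds for $X$.

The group $\pi_1(Y)$ has finitely many subgroups of each finite index. Hence any
finite $G\subseteq\Diff(Y)$ has a subgroup $G_1$ of bounded index whose elements
lift to $X$. The lifts form a finite subgroup of $\Diff(X)$ which maps onto
$G_1$. So the conclusion holds for $Y$.
\end{proof}

\begin{teo}\label{te:lefschetz}
Let $X$ be a closed oriented smooth manifold with a Lefschetz class $\omega$,
and suppose that $\Diff(X)$ is not Jordan. Then:
\begin{enumerate}
\item $H^*(X;\QQ)\simeq H^*(T^2;\QQ)\otimes B$ for some graded algebra $B$;
\item for arbitrarily large $m$ there are a finite subgroup $G$ of $\Diff(X)$, a
surjection $G\to T^2[m]$, and a smooth equivariant map $X\to T^2$.
\end{enumerate}
\end{teo}

\begin{proof}
By Theorem \ref{te:classtwo} we have $f(X,\omega)\ge2$, so (1) follows from Lemma
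\ref{le:lefschetz}(3).

For (2), consider the finite subgroups $G$ of $\Diff(X)$ which act trivially on
$H^*(X;\ZZ)$. We claim that $\rho(G)$ contains $(\ZZ/m)^2$ for arbitrarily large
$m$ as $G$ varies. Suppose instead that this only happens for $m\le m_0$. Each
$\rho(G)$ has at most $b_1(X)$ invariant factors, and all but the largest are at
most $m_0$. So $G$ has a subgroup $G_1$ of bounded index with $\rho(G_1)$ cyclic.
The map
$$
H^1\otimes\QQ/\ZZ\to\Hom(H^1,\QQ/\ZZ),\qquad b\mapsto Q(\,\cdot\,,b),
$$
has a finite kernel $N$, because $Q$ is nondegenerate. By Lemma
\ref{le:lefschetz}(1) it sends $\phi(G_1)$ to a cyclic group. Hence $\phi(G_1)$
has a cyclic subgroup of index at most $|N|$. Lemma \ref{le:structure} with $s=1$
now gives an abelian subgroup of $G$ of bounded index, with at most $n+1$
generators. By Lemma \ref{le:quoted}(1), $\Diff(X)$ is Jordan. This
contradiction proves the claim.

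Passing to subgroups, we obtain groups $G$ with $\rho(G)\simeq(\ZZ/m)^2$ and $m$
arbitrarily large. Every character of a finite subgroup of the torus
$\Hom(H^1,\RR/\ZZ)$ is given by evaluation at an element of $H^1$. So there are
$a_1,a_2\in H^1$ such that $g\mapsto(\rho(g)(a_1),\rho(g)(a_2))$ maps $G$ onto
$T^2[m]$.

Represent $a_i$ by a closed $G$-invariant $1$-form, and integrate this form to a
smooth map $\alpha_i:X\to\RR/\ZZ$. The difference $\alpha_i(gx)-\alpha_i(x)$ has
zero differential, so it is a constant $\tau_i(g)$. Thus $\alpha_i$ is
equivariant for the action of $G$ on $\RR/\ZZ$ through the character $\tau_i$.
For this action, $d_2$ sends the generator of $H^1(\RR/\ZZ;\ZZ)$ to the Euler
class of the circle bundle over $BG$, which corresponds to $\tau_i$ up to a
universal sign. By naturality $\tau_i(g)=\pm\rho(g)(a_i)$. Hence
$(\tau_1,\tau_2)$ and $(\alpha_1,\alpha_2)$ are the required maps.
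\end{proof}

\begin{cor}\label{co:kahler}
Theorem A holds. Moreover, a manifold as in Theorem A{\rm(1)} has a Lefschetz
class $\omega$ with $f(X,\omega)=0$.
\end{cor}

\begin{proof}
By the hard Lefschetz theorem, a K\"ahler class satisfies the two conditions
which define a Lefschetz class. These conditions are open in $H^2(X;\RR)$ and
invariant under scaling, so $X$ has an integral Lefschetz class $\omega$. Part
(2) of Theorem A follows from Theorem \ref{te:lefschetz}, and part (3) from Lemma
\ref{le:pullback}.

The cup product is a morphism of rational Hodge structures. Hence $\Der(X)$ is a
Hodge structure, and its image in $\Hom(H^1,\QQ)$ is a Hodge substructure of
weight $-1$. This image therefore has even dimension, which by Lemma
\ref{le:lefschetz}(2) is $f(X,\omega)$. In the situation of part (1), Lemma
\ref{le:lefschetz}(3) gives $f(X,\omega)<2$. So $f(X,\omega)=0$, and Theorem
\ref{te:classtwo} gives $\mathcal J(C_0,n)$.
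\end{proof}

For continuous actions there is no signature operator. At odd primes we can use
Sullivan's orientation in its place. Together with Corollary \ref{co:kahler},
the next theorem proves Theorem C.

\begin{teo}\label{te:topological}
Let $X$ be a closed oriented topological $2n$-manifold, and suppose that
$\omega\in H^2(X;\ZZ)$ satisfies $\int_X\omega^n\ne0$ and $f(X,\omega)=0$. Then the
groups of homeomorphisms of $X$ of odd order satisfy $\mathcal J(C,n)$ for some
$C$.
\end{teo}

\begin{proof}
We first prove Lemma \ref{le:fixedpoint} for homeomorphisms of odd prime power
order. Oriented topological $\RR^d$-bundles have natural Thom classes in
$KO[1/2]$, and hence in $K[1/2]$ \cite[Chap.~5]{MM}. So a bundle $\pi:E\to Y$ with
oriented fibre $X$, over a finite complex $Y$, has a pushforward
$\pi_!:K^0(E)[1/2]\to K^0(Y)[1/2]$. It is $K^0(Y)$-linear and compatible with
pullbacks. When $Y$ is a point it is given by $\xi\mapsto\int_X\ch(\xi)\,\mathcal T$,
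for a class $\mathcal T\in H^*(X;\QQ)$ with nonzero constant term. The polynomial
$I(j)=\int_Xe^{j\omega}\mathcal T$ has degree $n$. Fix an integer $j$ with
$I(j)\ne0$, and let $\delta$ be the absolute value of the numerator of
$I(j)\in\ZZ[1/2]$.

Let $\Gamma=\langle g\rangle$ be a $p$-group, with $p$ odd, which acts on $X$,
trivially on $H^*(X;\ZZ)$ and with $\phi(g)=0$. As before, $\omega$ extends to
$H^2(X_\Gamma;\ZZ)$. Let $L$ be the corresponding line bundle on $X_\Gamma$. Push
$L^j$ forward over the finite skeleta of $B\Gamma$ and pass to the limit. By
Atiyah's completion theorem \cite{At} we obtain an element
$\tau\in R(\Gamma)\otimes\ZZ_p$ with $\dim\tau=I(j)$.

Let $\Gamma_0$ be the largest subgroup of $\Gamma$ with a fixed point, and let
$\chi$ be a linear character with kernel $\Gamma_0$. All stabilizers lie in
$\Gamma_0$, so the line bundle on $X_\Gamma$ defined by $\chi$ is pulled back
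from the compact space $X/\Gamma$. Hence $(\chi-1)^N=0$ in $K^0(X_\Gamma)$ for
some $N$, and by linearity $(\chi-1)^N\tau=0$. So the character of $\tau$
vanishes outside $\Gamma_0$. By Lemma \ref{le:divisibility},
$[\Gamma:\Gamma_0]$ divides $\delta$, and $g^\delta$ has a fixed point.

Now let $G$ be a group of homeomorphisms of $X$ of odd order. By Lemmas
\ref{le:quoted}(1) and \ref{le:fluxrank}, we may assume that $G$ is nilpotent,
acts trivially on $H^*(X;\ZZ)$, and has $\phi=0$. By Lemma \ref{le:pgroups}(1)
and Lemma \ref{le:quoted}(2),(3), each Sylow subgroup $P$ of $G$ has a subgroup
of bounded index with a fixed point. This subgroup embeds in $\GL(2n,\RR)$ by
Lemma \ref{le:quoted}(4). By Jordan's theorem it contains an abelian subgroup
$A_p$ with $[P:A_p]\le c$, where $c$ depends only on $X$ and $\omega$. An abelian
subgroup of $\GL(2n,\RR)$ of odd order has at most $n$ generators, and $A_p=P$
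for $p>c$. Therefore $\prod_pA_p$ is abelian, has at most $n$ generators, and has
index at most $c^c$ in $G$. This completes the proof of the theorem.
\end{proof}

\end{document}
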